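\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Exn}{\textup{Exactly-}$n$}
\newcommand{\dig}{\operatorname{dig}}
\newcommand{\val}{\operatorname{val}}

\title{On the Communication Complexity of High-Dimensional Permutations:\\ Beyond Rankin's Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \Exn{} problem, $k$ players in the Number On the Forehead model must decide whether their integer inputs add up to $n$. Linial, Pitassi and Shraibman found an explicit protocol of cost $O(\sqrt{\log n})$ for three players. For $k$ players the best known cost has been $O_k((\log n)^{1/\lceil\log_2 k\rceil})$, with an exponent that goes back to Rankin's 1961 construction of progression-free sets.

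We give an explicit deterministic protocol of cost $O_k((\log n)^{1/(k-1)})$, which improves the exponent for every $k\ge4$. The same improvement follows for corner-free sets in every dimension above two, and for the lower bounds in the hypergraph removal lemma and the density Hales--Jewett theorem.

We also show that every $(k-1)$-dimensional permutation of order $n$ has a protocol of cost $(\frac1k+o(1))\log_2 n$. This is optimal for almost all permutations, and is new even for Latin squares.
\end{abstract}

\section{Introduction}

In the Number On the Forehead (NOF) model of Chandra, Furst and Lipton \cite{CFL}, each of $k$ players sees all the arguments of a function but one, and the players evaluate the function by writing on a common blackboard. The first problem studied in this model was \Exn: given $x_1,\ldots,x_k\in[n]$, decide whether $x_1+\cdots+x_k=n$. With shared randomness a constant number of bits suffices. The deterministic complexity is far harder to understand, because it is governed by the density of subsets of $[n]^{k-1}$ that contain no corner.

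Linial, Pitassi and Shraibman \cite{LPS} placed this problem in the setting of high-dimensional permutations. These are the functions $f:[n]^k\to\{0,1\}$ for which any $k-1$ arguments extend to exactly one accepted input. They proved lower bounds for this class and gave the first algorithmic protocol for \Exn, for three players. They proposed the design of protocols as a way to obtain new combinatorial constructions, and asked for better bounds when $k>3$.

This approach has since improved the leading constants \cite{LS,Green,HPSSS}. The exponent of $\log n$, however, has remained the one supplied by the progression-free sets of Behrend \cite{Behrend} and Rankin \cite{Rankin}. Our aim is to improve the exponent.

\subsection{Our Contributions}

Throughout, logarithms are to base $2$, and $O_k(\cdot)$ hides a constant that depends only on $k$.

\subsubsection{Upper Bounds}

Our main result (Theorem~\ref{thm:main} and Corollary~\ref{cor:groups}) is an explicit deterministic $k$-player protocol for \Exn{} of cost
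\[
O\!\left(2^k\,k\log k\cdot(\log n)^{1/(k-1)}\right).
\]
The previous record, due to Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman \cite{HPSSS}, has exponent $1/\lceil\log k\rceil$. The two exponents compare as follows.
\begin{center}
\begin{tabular}{l|ccccccc}
players & 3 & 4 & 5 & 6 & 7 & 8 & 9\\ \hline
previous exponent & $1/2$ & $1/2$ & $1/3$ & $1/3$ & $1/3$ & $1/3$ & $1/4$\\
new exponent & $1/2$ & $1/3$ & $1/4$ & $1/5$ & $1/6$ & $1/7$ & $1/8$
\end{tabular}
\end{center}

The idea is already visible with four players. As in \cite{LPS}, write the inputs with $d$ digits in a base $q\approx n^{1/d}$, and spend $O(d)$ bits on the carries. It remains to test whether $\Delta=x+y+z+w$ vanishes, where $x,y,z,w\in\Z^d$ have coordinates of size $O(q)$. Since
\[
\|\Delta\|^2=\ip{x}{\Delta}+\ip{y}{\Delta}+\ip{z}{\Delta}+\ip{w}{\Delta},
\]
it suffices to test that each of these four inner products is zero. The first test reads
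\[
\ip xy+\ip xz+\ip xw=-\|x\|^2 .
\]
Consider the three players who see $x$. All of them know the right-hand side, and each of them knows two of the three terms on the left. So they face a three-player instance of the original problem, with numbers of size only $O(dq^2)$. The other three tests are of the same kind. The total cost is $O(d+\sqrt{(\log n)/d+\log d})$, which is $O((\log n)^{1/3})$ for $d\approx(\log n)^{1/3}$. In general, each round of this reduction uses up one player, whereas each round of Rankin's recursion uses up half of them.

The protocol has the following combinatorial consequences (Corollary~\ref{cor:comb}). In each of them $k-1$ replaces the earlier $\lceil\log k\rceil$.
\begin{itemize}
\item There are corner-free subsets of $[N]^{k-1}$ of density $2^{-O_k((\log N)^{1/(k-1)})}$.
\item There are subsets of $[k]^n$ of density $2^{-O_k((\log n)^{1/(k-1)})}$ with no combinatorial line.
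\item In the removal lemma for cliques of order $k$ in $(k-1)$-uniform hypergraphs, one must take $\delta\le 2^{-\Omega_k((\log(1/\epsilon))^{k-1})}$.
\end{itemize}

We then use the protocol as a subroutine for arbitrary permutations. Theorem~\ref{thm:all} shows that every $(k-1)$-dimensional permutation of order $n$ has deterministic complexity at most
\[
\tfrac1k\log n+O_k\!\left((\log n)^{1/(k-1)}\right).
\]

\subsubsection{Lower Bounds}

It was shown in \cite{LPS} that almost every permutation requires $\Omega(\frac{\log n}{k})$ bits, and the authors asked whether the dependence on $k$ can be removed. Our last upper bound shows that it cannot. Keeping track of the constant in their counting argument, we conclude that both the maximum and the typical complexity of a permutation are $(\frac1k+o(1))\log n$ (Corollary~\ref{cor:tight}).

We do not improve the lower bounds of \cite{LPS} that hold for \emph{every} permutation, nor the cost of \Exn{} for three players.

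\subsection{Related Work}

Chandra, Furst and Lipton \cite{CFL} obtained protocols for \Exn{} from sets with no $k$-term arithmetic progression. Behrend's sets \cite{Behrend} give cost $O(\sqrt{\log n})$, and Rankin's sets \cite{Rankin} give $O_k((\log n)^{1/\lceil\log k\rceil})$. Beigel, Gasarch and Glenn \cite{BGG} considered the analogous problem over abelian groups. The explicit protocol of \cite{LPS} transmits a carry vector and then a squared norm. We take the first of these two steps from there, and the use of digits and Euclidean norms is Behrend's.

For three players the leading constant was lowered by Linial and Shraibman \cite{LS} and then by Green \cite{Green}. The work closest to ours is \cite{HPSSS}, which makes Rankin's protocol explicit and lowers its leading constant for every $k>3$. The corresponding construction for the density Hales--Jewett problem is due to Polymath \cite{Polymath}. A related use of quadratic forms appears in the work of Fox, Sah, Sawhney, Stoner and Zhao \cite{FSSSZ} on popular differences. They map three-dimensional corners to solutions of a linear equation and then apply a Behrend-type construction.

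In the other direction, every Latin square requires $\Omega(\log\log\log n)$ bits \cite{LPS}. Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} proved that \Exn{} requires $(\log n)^{\Omega(1)}$ bits for three players and $\Omega(\log\log\log\log n)$ bits for four.

For arbitrary Latin squares, the best general upper bound we know of is $\frac12\log n+O(1)$, due to Christandl, Fawzi, Ta and Zuiddam \cite{CFTZ} (see the account in \cite{AB}). Almost all Latin squares require $\frac13\log n-O(1)$ bits \cite{LPS,AB}. Alman and B{\l}asiok \cite{AB} used the laser method to match the coefficient $\frac13$ for products of three Latin squares. Our proof of Theorem~\ref{thm:all} uses a random homomorphism into a Ruzsa--Szemer\'edi type structure. Nie, Spiro and Verstraete \cite{NSV} used this device to find large triangle-free subhypergraphs.

\medskip
\noindent{\bf Organization.} Section~\ref{sec:basics} fixes the definitions. Section~\ref{sec:comb} explains how protocols yield combinatorial constructions. The new protocols are in Section~\ref{sec:upper}, and the matching lower bound for typical permutations is in Section~\ref{sec:lower}. Section~\ref{sec:open} lists open problems. The only outside result needed in the proofs is Keevash's count of permutations, which is used in Section~\ref{sec:lower} alone.

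\section{Basics}\label{sec:basics}

\subsection{NOF Communication Complexity}

Let $f:X_1\times\cdots\times X_k\to\{0,1\}$. On input $y=(y_1,\ldots,y_k)$, player $i$ sees every $y_j$ with $j\ne i$. In a deterministic protocol, the content of the blackboard determines who speaks next, or else determines the output. Each bit depends only on the blackboard and on what the speaker sees. The final content of the blackboard is the \emph{transcript}. The \emph{cost} is the largest length of a transcript, so a protocol of cost $c$ has at most $2^c$ transcripts. We write $D_k(f)$ for the least cost of a protocol that computes $f$.

\begin{fact}[\cite{CFL}]\label{fact:star}
Let $y,y^1,\ldots,y^k$ be inputs such that $y^i$ agrees with $y$ outside coordinate $i$. If a protocol has the same transcript $\tau$ on $y^1,\ldots,y^k$, then its transcript on $y$ is also $\tau$.
\end{fact}

\begin{proof}
Suppose that the run on $y$ has so far produced a proper prefix of $\tau$, and that player $i$ speaks next. This player cannot distinguish $y$ from $y^i$, and therefore writes the next bit of $\tau$.
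\end{proof}

It is convenient to work with a symmetric form of \Exn.

\begin{definition}
In the \emph{zero-sum problem of height $M$}, the inputs are integers $a_1,\ldots,a_k\in[-M,M]$, and they are accepted iff $a_1+\cdots+a_k=0$. We denote its deterministic NOF complexity by $C_k(M)$.
\end{definition}

\subsection{Permutations and Stars}

A \emph{line} in $[n]^k$ is a set obtained by fixing all coordinates but one. A \emph{$(k-1)$-dimensional permutation of order $n$} \cite{LL} is a function $f:[n]^k\to\{0,1\}$ that takes the value $1$ exactly once on each line. We call the $n^{k-1}$ points of $f^{-1}(1)$ its \emph{entries}. For $k=3$ these objects are the Latin squares. If $G$ is an abelian group of order $n$ and $T\in G$, then the function $f^G_{k,T}$ that accepts $(x_1,\ldots,x_k)\in G^k$ iff $\sum_i x_i=T$ is a permutation.

\begin{definition}
Let $f$ be a permutation. For $y\in[n]^k$, let $y^i$ be the entry that agrees with $y$ outside coordinate $i$. If $f(y)=0$, then $\{y^1,\ldots,y^k\}$ is the \emph{star} with \emph{center} $y$. We let $\alpha_k(f)$ be the largest size of a set of entries that contains no star, and $\chi_k(f)$ the least number of colors in a coloring of the entries with no monochromatic star.
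\end{definition}

Note that $y^i_i\ne y_i$ for each $i$ when $y$ is the center of a star, and that $\alpha_k(f)\ge n^{k-1}/\chi_k(f)$. As in \cite{LPS}, we write $\alpha_k(n,n)$ for the maximum of $\alpha_k(f)$, and $\chi_k(n,n)$ for the minimum of $\chi_k(f)$, over permutations of order $n$.

\begin{lemma}[\cite{CFL,LPS}]\label{lem:chi}
Every permutation $f$ satisfies $\log\chi_k(f)\le D_k(f)\le\lceil\log\chi_k(f)\rceil+k-1$.
\end{lemma}

\begin{proof}
Given a protocol, color each entry by its transcript. By Fact~\ref{fact:star} the center of a monochromatic star would be accepted, so there is no such star.

Conversely, fix a coloring with no monochromatic star. On input $y$, player $i$ can compute $y^i$. Player $k$ writes the color of $y^k$, and every other player $i$ reports whether $y^i$ has this color. All the colors agree iff $f(y)=1$.
\end{proof}

\section{From Protocols to Additive Combinatorics}\label{sec:comb}

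A \emph{corner} in $[N]^{k-1}$ is a set $\{x,x+te_1,\ldots,x+te_{k-1}\}$ with $t\ne0$, where the $e_i$ are the standard basis vectors. A \emph{combinatorial line} in $[k]^n$ is obtained from a word of length $n$ over $[k]\cup\{*\}$ that contains at least one $*$. It consists of the $k$ words in which all the symbols $*$ are replaced by one and the same letter. A \emph{clique} in a $(k-1)$-uniform hypergraph is a set of $k$ vertices, every $k-1$ of which form an edge.

The following reductions are known; see \cite{CFL}, \cite{Polymath,Shraibman} and \cite{LPS} respectively. We prove them in the form that we need.

\begin{proposition}\label{prop:transfer}
Let $k\ge3$.
\begin{enumerate}
\item The grid $[N]^{k-1}$ has a coloring with at most $2^{C_k(kN)}$ colors and no monochromatic corner.
\item The cube $[k]^n$ has a coloring with at most $2^{C_k(n)}$ colors and no monochromatic combinatorial line.
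\item Let $f$ be a $(k-1)$-dimensional permutation of order $n$, and let $t\ge1$. There is a $(k-1)$-uniform hypergraph on $v=knt$ vertices that has at most $v^k/n$ cliques, and that cannot be made clique-free by deleting fewer than $\alpha_k(f)\,t^{k-1}$ edges.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Color $x$ by the transcript of an optimal zero-sum protocol on the accepted input $(x,-\sum_j x_j)$. Suppose that $\{x,x+te_1,\ldots,x+te_{k-1}\}$ is monochromatic, and put $y=(x,-t-\sum_jx_j)$. The input associated with $x+te_i$ agrees with $y$ outside coordinate $i$, and the input associated with $x$ agrees with $y$ outside coordinate $k$. By Fact~\ref{fact:star} the protocol accepts $y$, although its coordinates sum to $-t\ne0$.

(2) If a word has $n_i$ occurrences of the letter $i$, color it by the transcript on the accepted input $(n_1,\ldots,n_{k-1},n_k-n)$. Consider a line whose defining word has $t\ge1$ symbols $*$ and $a_i$ occurrences of $i$. Its points are associated with the inputs $y+te_1,\ldots,y+te_k$, where $y=(a_1,\ldots,a_{k-1},a_k-n)$. The coordinates of $y$ sum to $-t$, so by Fact~\ref{fact:star} the line is not monochromatic.

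(3) Let $S$ be a star-free set of $\alpha_k(f)$ entries. The vertex set consists of $k$ copies of $[n]\times[t]$, and the \emph{label} of a vertex is its first coordinate. A set of $k-1$ vertices from distinct parts is an edge if its labels are the corresponding coordinates of a member of $S$.

A clique has one vertex in each part, and its labels form a point $y$ with $y^1,\ldots,y^k\in S$. Since $S$ is star-free, $y$ is an entry, so $y=y^1\in S$. Conversely, every choice of vertices whose labels form a member of $S$ is a clique. Hence there are exactly $|S|t^k\le v^k/n$ cliques. Each edge lies in exactly $t$ of them, so at least $|S|t^{k-1}$ edges must be deleted.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

Our protocol passes through a sequence of auxiliary problems, each handled by a subset of the $k$ players. We say that a quantity is \emph{known} to a player if it is determined by the inputs that this player sees and by the current content of the blackboard.

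\begin{definition}
Let $A\subseteq[k]$ with $|A|\ge2$. An \emph{equation on $A$} is a family of integers $(a_j)_{j\in A}$, called its \emph{terms}, such that $a_j$ is known to every player in $A\setminus\{j\}$. It \emph{holds} if $\sum_{j\in A}a_j=0$. It has \emph{height at most $M$} if $|a_j|\le M$ for every $j$ and every input. A \emph{vector equation of dimension $d$} is defined in the same way with terms in $\Z^d$, and its height bounds the absolute values of all coordinates.
\end{definition}

The players in $A$ can decide whether an equation of height at most $M$ holds by running a zero-sum protocol, at cost $C_{|A|}(M)$.

\subsection{From Vectors to Fewer Players}

The next lemma is the new step. It requires no communication.

\begin{lemma}\label{lem:drop}
Let $|A|\ge3$, and let $(b_j)_{j\in A}$ be a vector equation of dimension $d$ and height at most $B$. For each $i\in A$ there is an equation on $A\setminus\{i\}$ of height at most $2dB^2$, such that the vector equation holds iff all of these $|A|$ equations hold.
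\end{lemma}

\begin{proof}
Fix $i\in A$, and let $j_0$ be the least element of $A\setminus\{i\}$. Define
\[
a_{j_0}=\ip{b_i}{b_{j_0}}+\|b_i\|^2,\qquad a_j=\ip{b_i}{b_j}\quad\text{for } j\in A\setminus\{i,j_0\}.
\]
For every $j\in A\setminus\{i\}$, the number $a_j$ depends only on $b_i$ and $b_j$, so it is known to every player in $A\setminus\{i,j\}$. These numbers therefore form an equation on $A\setminus\{i\}$, of height at most $2dB^2$. Their sum is $\ip{b_i}{\Delta}$, where $\Delta=\sum_{j\in A}b_j$.

If $\Delta=0$, then all $|A|$ equations hold. If they all hold, then $\|\Delta\|^2=\sum_{i\in A}\ip{b_i}{\Delta}=0$.
\end{proof}

\subsection{An Algorithmic Protocol for the Zero-Sum Problem}

We need two more reductions. The first is a version of the carry step of \cite{LPS}.

\begin{lemma}\label{lem:digits}
Let $(a_j)_{j\in A}$ be an equation of height at most $M$, and let $q\ge2$ and $d\ge1$ be integers with $q^d>kM$. After one player writes at most $d\lceil\log 2k\rceil$ bits, there is a vector equation on $A$, of dimension $d$ and height at most $2kq$, that holds iff the given equation holds.
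\end{lemma}

\begin{proof}
For $v=(v_0,\ldots,v_{d-1})\in\Z^d$ put $\val(v)=\sum_r v_rq^r$. For an integer $a$ with $|a|<q^d$, let $\dig(a)\in\Z^d$ be the vector of base-$q$ digits of $|a|$, multiplied by the sign of $a$. Then $\val(\dig(a))=a$, and the coordinates of $\dig(a)$ have absolute value at most $q-1$.

Let $p$ be the least element of $A$. Player $p$ knows $a^*=-\sum_{j\in A\setminus\{p\}}a_j$, which satisfies $|a^*|<q^d$, and computes
\[
s=\dig(a^*)+\sum_{j\in A\setminus\{p\}}\dig(a_j).
\]
We have $\val(s)=0$ and $|s_r|\le k(q-1)$ for all $r$. For $0\le r\le d$ define the carry
\[
c_r=q^{-r}\sum_{u<r}s_uq^u .
\]
Since $\val(s)=0$, each $c_r$ is an integer and $c_0=c_d=0$. Moreover $|c_r|\le k(q^r-1)/q^r<k$. Player $p$ writes $c_1,\ldots,c_{d-1}$, using $\lceil\log 2k\rceil$ bits for each. Everyone now knows $s$, because $s_r=qc_{r+1}-c_r$.

Put $b_p=\dig(a_p)-s$, and $b_j=\dig(a_j)$ for $j\ne p$. Each $b_j$ is known to the players in $A\setminus\{j\}$, and its coordinates are at most $(k+1)(q-1)\le2kq$ in absolute value. Finally,
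\[
\sum_{j\in A}b_j=\dig(a_p)-\dig(a^*).
\]
This vanishes iff $a_p=a^*$, that is, iff the given equation holds.
\end{proof}

The second reduction lets each set of players deal with just one equation. It serves only to improve the dependence on $k$.

\begin{lemma}\label{lem:merge}
Let $M\ge1$ be an integer. Given at most $k$ equations on the same set $A$, each of height at most $M$, there is one equation on $A$ of height at most $(2kM)^k$ that holds iff all of them hold. No communication is needed.
\end{lemma}

\begin{proof}
Denote the equations by $(a^{(u)}_j)_{j\in A}$ for $u=0,1,\ldots$, and let $W=kM+1$. Put $a_j=\sum_uW^ua_j^{(u)}$. This number is known to the players in $A\setminus\{j\}$, and
\[
|a_j|\le M\,\frac{W^k-1}{W-1}\le W^k\le(2kM)^k .
\]
We have $\sum_ja_j=\sum_uW^u\sigma_u$, where $\sigma_u=\sum_ja_j^{(u)}$ satisfies $|\sigma_u|<W$. If every $\sigma_u$ is zero, then so is this sum. Otherwise, let $u$ be least with $\sigma_u\neq0$. Then the sum is not divisible by $W^{u+1}$, so it is nonzero.
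\end{proof}

\begin{theorem}\label{thm:main}
For all integers $k\ge3$ and $M\ge2$, there is an explicit deterministic protocol for the $k$-player zero-sum problem of height $M$ whose cost is
\[
O\!\left(2^k\,k\log k\cdot(\log M)^{1/(k-1)}\right).
\]
The implied constant is absolute.
\end{theorem}

\begin{proof}
Set
\[
R=\left\lceil(\log M)^{1/(k-1)}\right\rceil,\qquad d=4kR,\qquad K=2k\,(11+4\lceil\log k\rceil),
\]
and for $2\le\ell\le k$ set
\[
\beta_\ell=KR^{\ell-1},\qquad q_\ell=2^{\lceil\beta_\ell/d\rceil+1}.
\]
The protocol constructs one equation $E_A$ on each set $A\subseteq[k]$ with $|A|\ge2$, starting with the largest set. The terms of $E_{[k]}$ are the inputs.

\begin{enumerate}
\item For $\ell=k,k-1,\ldots,3$:
\begin{enumerate}
\item For each set $A$ of size $\ell$, in a fixed order, apply Lemma~\ref{lem:digits} to $E_A$ with base $q_\ell$ and dimension $d$.
\item Apply Lemma~\ref{lem:drop} to each of the resulting vector equations. Every set of size $\ell-1$ receives one equation from each of its $k-\ell+1$ supersets of size $\ell$.
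\item For each set $A'$ of size $\ell-1$, combine the equations that it received into $E_{A'}$, using Lemma~\ref{lem:merge}.
\end{enumerate}
\item For each pair $i<j$, let $a_i,a_j$ be the terms of $E_{\{i,j\}}$. Player $i$ writes $a_j$. Player $j$, who knows $a_i$, writes one bit that says whether $a_i+a_j=0$.
\item Accept iff all the checks in step 2 succeed.
\end{enumerate}

\emph{Heights.} We show by downward induction that $E_A$ has height at most $2^{\beta_\ell}$ when $|A|=\ell$. For $\ell=k$ this follows from $\log M\le R^{k-1}\le\beta_k$. Suppose that it is true for some $\ell\ge3$. Then $q_\ell^d\ge2^{\beta_\ell+d}>k\,2^{\beta_\ell}$, so Lemma~\ref{lem:digits} applies. The vector equations have height at most $2kq_\ell$, and the equations produced in step 1(b) have height at most $8k^2dq_\ell^2$. After step 1(c) the height is at most $(16k^3dq_\ell^2)^k$. Using $\log q_\ell\le\beta_\ell/d+2$ and $\log d=2+\log k+\log R$, we get
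\begin{align*}
k\log(16k^3dq_\ell^2)
&\le \frac{2k\beta_\ell}{d}+k\,(10+4\log k+\log R)\\
&\le \frac{\beta_\ell}{2R}+k\,(11+4\log k)R
\ \le\ \frac{\beta_{\ell-1}}2+\frac{KR}2\ \le\ \beta_{\ell-1}.
\end{align*}
The last inequality holds because $\ell-1\ge2$. This completes the induction.

\emph{Correctness.} By Lemmas~\ref{lem:drop}, \ref{lem:digits} and~\ref{lem:merge}, all the equations $E_A$ with $|A|=\ell$ hold iff all those with $|A|=\ell-1$ hold. Hence $E_{[k]}$ holds iff every $E_{\{i,j\}}$ holds, and this is what step 2 checks.

\emph{Cost.} Bits are written only in steps 1(a) and 2. Step 1(a) costs at most $d\lceil\log2k\rceil$ bits for each of fewer than $2^k$ sets. Step 2 costs $\beta_2+3=KR+3$ bits for each pair. The total is at most
\[
2^k\cdot4kR\,\lceil\log2k\rceil+\binom k2(KR+3)=O(2^k\,k\log k\cdot R),
\]
and $R\le2(\log M)^{1/(k-1)}$.
\end{proof}

\subsection{Protocols for Exactly-$n$ and for Abelian Groups}

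The three-player protocols of \cite{LPS} for \Exn, for $\Z_m^d$ and for $\Z^d$ now extend to more players as follows.

\begin{corollary}\label{cor:groups}
Let $k\ge3$ and $n,m\ge2$.
\begin{enumerate}
\item The $k$-player complexity of \Exn{} is $O(2^kk\log k\cdot(\log n)^{1/(k-1)})$.
\item If $G$ has order $n$ and is a product of $t$ cyclic groups, then for every $T\in G$,
\[
D_k(f^G_{k,T})\le t\lceil\log k\rceil+O_k\!\left((\log n)^{1/(k-1)}\right).
\]
\item Let $k\ge4$ and $T\in\Z^d$. Whether $x_1,\ldots,x_k\in[m]^d$ add up to $T$ can be decided with $O_k((\log md)^{1/(k-2)})$ bits.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Apply Theorem~\ref{thm:main} to $x_1,\ldots,x_{k-1},x_k-n$.

(2) Let $G=\Z_{m_1}\times\cdots\times\Z_{m_t}$, and represent its elements by vectors of least nonnegative residues. The map $\nu(x)=\sum_rx_r\,m_1\cdots m_{r-1}$ is additive on $\Z^t$, and it sends these representatives bijectively to $\{0,\ldots,n-1\}$. Player $k$ computes the element $x^*=T-x_1-\cdots-x_{k-1}$ of $G$, and then the vector $s=x_1+\cdots+x_{k-1}+x^*$, with addition in $\Z^t$. Since $0\le s_r<km_r$ and $s_r\equiv T_r\pmod{m_r}$, this player can announce $s$ with $t\lceil\log k\rceil$ bits. The numbers
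\[
\nu(x_1),\ \ldots,\ \nu(x_{k-1}),\ \nu(x_k)-\nu(s)
\]
form an equation of height at most $kn$. Their sum is $\nu(x_k)-\nu(x^*)$, which is zero iff $x_k=x^*$. Now apply Theorem~\ref{thm:main}.

(3) We may assume that $T\in[km]^d$, since otherwise the answer is always negative. Then $x_1,\ldots,x_{k-1},x_k-T$ is a vector equation of height at most $km$. By Lemma~\ref{lem:drop} the cost is at most $k\,C_{k-1}(2dk^2m^2)$, and we apply Theorem~\ref{thm:main} with $k-1$ players.
\end{proof}

\begin{corollary}\label{cor:comb}
For every $k\ge3$ there are constants $C,c>0$ such that the following statements hold for all $n\ge2$. Put $L(n)=2^{C(\log n)^{1/(k-1)}}$.
\begin{enumerate}
\item $\chi_k(n,n)\le L(n)$ and $\alpha_k(n,n)\ge n^{k-1}/L(n)$.
\item The grid $[n]^{k-1}$ can be partitioned into at most $L(n)$ corner-free sets. In particular, it has a corner-free subset of density at least $1/L(n)$.
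\item The cube $[k]^n$ can be partitioned into at most $L(n)$ sets with no combinatorial line. In particular, it has such a subset of density at least $1/L(n)$.
\item For every sufficiently small $\epsilon>0$ there are $(k-1)$-uniform hypergraphs, with an arbitrarily large number $v$ of vertices, that have at most $2^{-c(\log(1/\epsilon))^{k-1}}v^k$ cliques and cannot be made clique-free by deleting at most $\epsilon v^{k-1}$ edges.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:chi} and Corollary~\ref{cor:groups}(2) with $G=\Z_n$. Parts (2) and (3) follow from Proposition~\ref{prop:transfer} and Theorem~\ref{thm:main}.

For part (4), let $\lambda=\big(\frac1{2C}\log\frac1\epsilon\big)^{k-1}$ and $n=\lfloor2^\lambda\rfloor$, so that $L(n)\le\epsilon^{-1/2}$. Apply Proposition~\ref{prop:transfer}(3) to a permutation that attains $\alpha_k(n,n)$, with any $t\ge1$. If $\epsilon$ is small enough, the number of edges that must be deleted is at least $\sqrt\epsilon\,(v/k)^{k-1}>\epsilon v^{k-1}$, while the number of cliques is at most $v^k/n\le2^{-\lambda/2}v^k$.
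\end{proof}

\subsection{A Protocol for Every Permutation}

The next protocol is not explicit, since its hash functions are found by a probabilistic argument. It is deterministic once they are fixed.

\begin{theorem}\label{thm:all}
Let $k\ge3$ and $n\ge2$. Every $(k-1)$-dimensional permutation $f$ of order $n$ satisfies
\[
D_k(f)\le\tfrac1k\log n+O_k\!\left((\log n)^{1/(k-1)}\right).
\]
\end{theorem}

\begin{proof}
Let $m=\lceil(2kn)^{1/k}\rceil$, so that $2\le m\le3n^{1/k}$. By Corollary~\ref{cor:groups}(2), for each $\sigma\in\Z_m$ there is a protocol $P_\sigma$ for $f^{\Z_m}_{k,\sigma}$ of cost at most $c=O_k((\log n)^{1/(k-1)})$.

A \emph{hash} is a map $h:[n]^k\to\Z_m^k$ of the form $h(y)=(h_1(y_1),\ldots,h_k(y_k))$. It \emph{collapses} the star with center $y$ if $h(y^i)=h(y)$ for all $i$. An entry is \emph{safe} for $h$ if it lies in no star that $h$ collapses.

\medskip\noindent{\bf Step I: choosing the hashes.}
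Pick $h_1,\ldots,h_k:[n]\to\Z_m$ independently and uniformly at random. The star with center $y$ is collapsed iff $h_i(y^i_i)=h_i(y_i)$ for all $i$. Since $y^i_i\ne y_i$, this has probability $m^{-k}$. An entry lies in at most $kn$ stars, because the center of such a star is on one of the $k$ lines through the entry. So each entry is safe with probability at least $1-kn/m^k\ge\frac12$.

Now pick $J=\lfloor(k-1)\log n\rfloor+1$ independent hashes. The expected number of entries that are safe for none of them is at most $n^{k-1}2^{-J}<1$. We can therefore fix hashes $h^{(1)},\ldots,h^{(J)}$ such that every entry is safe for at least one.

\medskip\noindent{\bf Step II: the coloring.}
Give an entry $e$ the color $(j,\sigma,\tau)$, where $j$ is least such that $e$ is safe for $h^{(j)}$, $\sigma\in\Z_m$ is the sum of the coordinates of $h^{(j)}(e)$, and $\tau$ is the transcript of $P_\sigma$ on $h^{(j)}(e)$. Note that $\tau$ is an accepting transcript.

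Suppose that the star with center $y$ is monochromatic, of color $(j,\sigma,\tau)$, and write $h=h^{(j)}$. For each $i$, the vector $h(y^i)$ agrees with $h(y)$ outside coordinate $i$, and $P_\sigma$ has transcript $\tau$ on it. By Fact~\ref{fact:star}, $P_\sigma$ accepts $h(y)$. Thus $h(y)$ and $h(y^i)$ have the same sum of coordinates and differ in at most one coordinate, so they are equal. This means that $h$ collapses the star, which is impossible because $y^1$ is safe for $h$.

Hence $\chi_k(f)\le Jm2^c$. Since $\log m\le\frac1k\log n+2$ and $\log J=O_k((\log n)^{1/(k-1)})$, the theorem follows from Lemma~\ref{lem:chi}.
\end{proof}

The leading term in Theorem~\ref{thm:all} requires only a protocol of cost $o(\log m)$ for $\Z_m$, such as the one from \cite{CFL}. Theorem~\ref{thm:main} is responsible for the size of the error term.

\section{Lower Bounds}\label{sec:lower}

To see that Theorem~\ref{thm:all} is sharp, we repeat the counting argument of \cite{LPS} and keep track of its constant. We use the following enumeration, in which the upper bound is due to Linial and Luria and the lower bound to Keevash. Only the lower bound is needed.

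\begin{theorem}[\cite{LL,Keevash}]\label{thm:count}
For fixed $k\ge3$ and $n\to\infty$, the number of $(k-1)$-dimensional permutations of order $n$ is $\big((1+o(1))\,n/e^{k-1}\big)^{n^{k-1}}$.
\end{theorem}

\begin{corollary}\label{cor:tight}
Fix $k\ge3$. As $n\to\infty$, all but a $o(1)$ fraction of the $(k-1)$-dimensional permutations $f$ of order $n$ satisfy
\[
\tfrac1k\log n-2\ \le\ D_k(f)\ \le\ \tfrac1k\log n+O_k\!\left((\log n)^{1/(k-1)}\right),
\]
and the upper bound holds for all of them.
\end{corollary}

\begin{proof}
The upper bound is Theorem~\ref{thm:all}. Put $L=(n/(2e^{k-1}))^{1/k}$, and suppose that $\chi_k(f)\le L$. Fix a coloring of the entries by $\{1,\ldots,\lfloor L\rfloor\}$ with no monochromatic star, and give each line the color of its entry. Then $f(y)=1$ iff the $k$ lines through $y$ have the same color. So $f$ is determined by the colors of the $kn^{k-1}$ lines, and the number of permutations with $\chi_k(f)\le L$ is at most
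\[
L^{kn^{k-1}}=\big(n/(2e^{k-1})\big)^{n^{k-1}}.
\]
By Theorem~\ref{thm:count} this is a $o(1)$ fraction of all permutations. For every other permutation, Lemma~\ref{lem:chi} gives $D_k(f)>\log L\ge\frac1k\log n-\log e>\frac1k\log n-2$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}

Every additional player now lowers the exponent in the cost of \Exn. We end with some questions that this leaves open.

\begin{question}
Is there a $k\ge3$ for which \Exn{} has a protocol of cost $o((\log n)^{1/(k-1)})$?
\end{question}

A positive answer would have two implications.
\begin{itemize}
\item It would improve the constructions in Corollary~\ref{cor:comb} for that value of $k$.
\item It would carry over to every larger number of players. Indeed, Lemmas~\ref{lem:drop} and~\ref{lem:digits} give
\[
C_k(M)\le d\lceil\log2k\rceil+k\,C_{k-1}(8k^2dq^2)\qquad\text{whenever } q^d>kM .
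\]
\end{itemize}

\begin{question}
Are there subsets of $[n]$ of density $2^{-O((\log n)^{1/3})}$ with no four-term arithmetic progression?
\end{question}

Progression-free sets yield corner-free sets, but no converse is known. Our colorings depend on the inner products between individual inputs, and we do not see how to make them depend on a single linear form.

\begin{question}
Is $D_k(f)\le\frac1k\log n+O_k(1)$ for every permutation $f$? If not, what is the true second-order term in Corollary~\ref{cor:tight}?
\end{question}

\begin{question}
How small can the complexity of a $(k-1)$-dimensional permutation be? In particular, can it be $(\log n)^{o(1)}$ for some fixed $k$?
\end{question}

Even for Latin squares, the known bounds on this minimum remain $\Omega(\log\log\log n)$ and $O(\sqrt{\log n})$.

\begin{thebibliography}{99}

\bibitem{AB} J.~Alman and J.~B{\l}asiok. Matrix multiplication and number on the forehead communication. In \emph{CCC 2023}. arXiv:2302.11476.

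\bibitem{Behrend} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Nat. Acad. Sci. USA}, 32:331--332, 1946.

\bibitem{BGG} R.~Beigel, W.~Gasarch, and J.~Glenn. The multiparty communication complexity of Exact-$T$: improved bounds and new problems. In \emph{MFCS 2006}.

\bibitem{CFL} A.~K. Chandra, M.~L. Furst, and R.~J. Lipton. Multi-party protocols. In \emph{STOC 1983}, pages 94--99.

\bibitem{CFTZ} M.~Christandl, O.~Fawzi, H.~Ta, and J.~Zuiddam. Larger corner-free sets from combinatorial degenerations. In \emph{ITCS 2022}.

\bibitem{FSSSZ} J.~Fox, A.~Sah, M.~Sawhney, D.~Stoner, and Y.~Zhao. Triforce and corners. \emph{Math. Proc. Cambridge Philos. Soc.}, 169:209--223, 2020.

\bibitem{Green} B.~Green. Lower bounds for corner-free sets. \emph{New Zealand J. Math.}, 51, 2021.

\bibitem{HPSSS} L.~Hambardzumyan, T.~Pitassi, S.~Sherif, M.~Shirley, and A.~Shraibman. An improved protocol for ExactlyN with more than 3 players. In \emph{ITCS 2024}. arXiv:2309.06554.

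\bibitem{JLLOS} M.~Jaber, Y.~P. Liu, S.~Lovett, A.~Ostuni, and M.~Sawhney. Quasipolynomial bounds for the corners theorem. In \emph{FOCS 2025}. arXiv:2504.07006.

\bibitem{Keevash} P.~Keevash. The existence of designs II. arXiv:1802.05900.

\bibitem{LL} N.~Linial and Z.~Luria. An upper bound on the number of high-dimensional permutations. \emph{Combinatorica}, 34:471--486, 2014.

\bibitem{LPS} N.~Linial, T.~Pitassi, and A.~Shraibman. On the communication complexity of high-dimensional permutations. In \emph{ITCS 2019}. arXiv:1706.02207.

\bibitem{LS} N.~Linial and A.~Shraibman. Larger corner-free sets from better NOF exactly-$N$ protocols. \emph{Discrete Analysis}, 2021:19.

\bibitem{NSV} J.~Nie, S.~Spiro, and J.~Verstraete. Triangle-free subgraphs of hypergraphs. arXiv:2004.10992.

\bibitem{Polymath} D.~H.~J. Polymath. Density Hales--Jewett and Moser numbers. arXiv:1002.0374.

\bibitem{Rankin} R.~A. Rankin. Sets of integers containing not more than a given number of terms in arithmetical progression. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 65:332--344, 1961.

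\bibitem{Shraibman} A.~Shraibman. A note on multiparty communication complexity and the Hales--Jewett theorem. \emph{Inform. Process. Lett.}, 139, 2018.

\end{thebibliography}

\end{document}
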